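# Limiting absorption for Maxwell's equations and the Neumann–Poincaré spectrum on curvilinear polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the limiting absorption principle for electromagnetic scattering by a body with negative permittivity or permeability whose boundary has edges, vertices and conical tips. For a polyhedron it holds at every frequency and for all real material constants outside an explicit finite set determined by the dihedral angles. For the cube this set is $\{-3,-1,-1/3,0\}$. The fields have convergent expansions in fractional powers of the absorption. We also treat curved edges, including analytic edges of varying angle. For all these shapes, when they are Lipschitz domains, we prove that the Neumann–Poincaré operator has no singular continuous spectrum and that its eigenvalues can accumulate only at finitely many explicit points.

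## 1. Introduction

Let $D\subset\mathbb R^3$ be bounded and open. For $\kappa\in\mathbb C$, let $a_\kappa$ equal $\kappa$ in $D$ and $1$ outside. We study

$$\operatorname{curl}E=i\omega(a_\mu H+F_m),\qquad \operatorname{curl}H=-i\omega(a_\varepsilon E+F_e),\qquad \omega>0. \tag{1}$$

If $\partial D$ has singular points, there can be whole intervals of negative *critical* values of $\varepsilon$ and $\mu$ for which (1) is ill posed among fields of finite energy. The physical solution should be the limit of solutions with vanishing absorption. The question is whether this limit exists. Its quasi-static counterpart is the question of the spectral type of the Neumann–Poincaré (NP) operator.

### Previous results

- **Smooth interfaces and noncritical contrasts.** Nguyen and Sil [17] proved limiting absorption for $C^1$ interfaces. Bonnet-Ben Dhia, Chesnel and Ciarlet [3] proved Fredholmness for noncritical contrasts.
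- **Planar corners.** Bonnet-Ben Dhia, Chesnel and Claeys [4] found the radiation condition at a corner. Perfekt [19] proved limiting absorption and absence of singular continuous spectrum for the planar NP operator.
- **Conical tips with smooth base.** Bonnet-Ben Dhia, Chesnel and Rihani [1] proved limiting absorption for (1) in a cavity, with noncritical $\mu$ and a single nondegenerate propagating singularity. In [2] they allow both coefficients to be critical, and obtain limiting absorption whenever it holds for the two scalar problems. Both papers exclude edges. The conclusion of [1] poses the edge problem, with its continuum of singularities, and notes that even the scalar case is open.
- **Edges and polyhedra.** Perfekt [18] located the spectrum of an infinite wedge. De León-Contreras and Perfekt [8] characterized the essential spectrum of flat polyhedra as a set. Helsing and Perfekt [12] showed that the polarizability of the cube has a limit at *almost every* real contrast.

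To my knowledge, neither limiting absorption at prescribed critical contrasts nor absence of singular continuous spectrum was known for any three-dimensional polyhedron.

### Domains

In cylindrical coordinates $(r,\phi,z)$, let $W_\alpha=\{|\phi|<\alpha/2\}$, $0<\alpha<2\pi$. A *chart* at $x\in\partial D$ is a local $C^{1,1}$ diffeomorphism $\Phi$, with $\Phi(0)=x$ and $d\Phi(0)$ orthogonal, that maps an open cone $C_x$ onto $D$ near $x$. We call $x$:

- a *face point* if it has a $C^2$ chart with $C_x=W_\pi$;
- an *edge point* of angle $\alpha(x)\ne\pi$ if it has a $C^2$ chart with $C_x=W_{\alpha(x)}$;
- otherwise, a *vertex* if it has a chart that is $C^2$ away from $0$, and every nonzero point of $\partial C_x$ is a face or edge point of $C_x$.

We assume that every boundary point is of one of these types. There are then finitely many vertices. Let $\mathcal A$ consist of the critical values of $\alpha$ along the edges, together with the dihedral angles of the vertex cones.

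Call $D$ **admissible** if $\mathcal A$ is finite and every edge on which $\alpha$ is not constant has real-analytic charts.

Examples with constant angle along each edge are Lipschitz polyhedra, circular cylinders, lenses, and the conical tips of [1]. For them $\mathcal A$ is the set of dihedral angles. Bodies cut out by real-analytic surfaces in general position are also admissible. Define

$$\Sigma=\{0,-1\}\cup\Big\{-\Big(\frac{2\pi-\alpha}{\alpha}\Big)^{\pm1}:\alpha\in\mathcal A\Big\}.$$

For real $\kappa\notin\Sigma$, let $Z(\kappa)$ be the set of edge points where $\kappa=-(2\pi/\alpha(x)-1)^{\pm1}$. At these points $\alpha'\neq0$, and they cannot accumulate at a vertex. So $Z(\kappa)$ is finite. **It is empty when the angles are constant along the edges.**

### Results

Fix $1\le p<2<q$. We introduce absorption by replacing $(\varepsilon,\mu)$ with $(\varepsilon+i\delta,\mu+i\nu\delta)$. Here $\nu>0$ is fixed, and $\nu=0$ is also allowed when $\mu>0$.

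**Theorem 1.** *Let $D$ be admissible, $\omega>0$ and $\varepsilon,\mu\in\mathbb R\setminus\Sigma$. Put $Z=Z(\varepsilon)\cup Z(\mu)$, and assume $\varepsilon\mu\ne1$ if $Z\neq\emptyset$. Let $F=(F_e,F_m)\in L^q$ have compact support disjoint from $Z$. Let $u_\delta=(E_\delta,H_\delta)\in L^2_{\rm loc}$ be the solution of (1) with absorption $\delta>0$ that satisfies the Silver–Müller radiation condition.*

*Then $u_\delta$ converges in $L^p_{\rm loc}(\mathbb R^3\setminus Z)$, as $\delta\downarrow0$, to a radiating solution $u_0$ of (1) in $\mathbb R^3\setminus Z$. Moreover, for some integer $N\geq1$,*

$$u_\delta=u_0+\sum_{k\ge1}\delta^{k/N}u^{(k)}.$$

*On each compact subset of $\mathbb R^3\setminus Z$, the series converges in $L^p$ for small $\delta$.*

There are no exceptional frequencies. Nothing is assumed about the number or degeneracy of the vertex singularities, or about NP eigenvalues. Incident plane waves are covered, since a cutoff turns them into compactly supported sources. The restriction $p<2$ is natural, because the waves travelling into edges and vertices have infinite energy.

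Let $\mathsf K^*$ be the NP operator, self-adjoint on $H^{-1/2}(\partial D)$ with the single-layer inner product [14, 8]. We normalize it so that the equilibrium density has eigenvalue $1/2$.

**Theorem 2.** *Let $D$ be an admissible Lipschitz domain, and put*

$$\Lambda=\{0,\pm\tfrac12\}\cup\{\pm\tfrac12(1-\alpha/\pi):\alpha\in\mathcal A\}.$$

*Then $\mathsf K^*$ has no singular continuous spectrum. Its eigenvalues outside $\Lambda$ have finite multiplicity and can accumulate only at $\Lambda$.*

*If the angles are constant along the edges, the polarizability measure has a real-analytic density outside a closed set that accumulates only at $\Lambda$.*

Embedded eigenvalues can occur: see [16] for a surface with a conical point and infinitely many of them.

We also treat the cavity setting of [1, 2].

**Theorem 3.** *Let $D$ be admissible with constant angles along its edges, and let $\Omega\supset\overline D$ be a bounded Lipschitz domain. There is a closed set $\Sigma'\supset\Sigma$, accumulating only at $\Sigma$, with the following property.*

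*Let $\varepsilon,\mu\in\mathbb R\setminus\Sigma'$. Suppose that (1) in $\Omega$, with perfectly conducting boundary and $F=0$, has no nonzero $L^2$ solution. Then, for every $F\in L^q$ compactly supported in $\Omega$, the absorbing solution $u_\delta\in L^p(\Omega)$ extends holomorphically to $\delta=0$.*

We make no claim at the contrasts in $\Sigma$, or about the fields at the points of $Z$.

### Method

We continue the scalar resolvent across the critical interval, as an operator from $L^q$ to $L^p$. This loses an arbitrarily small amount of integrability, whereas a commutator with a cutoff gains a full derivative. So local continuations can be glued.

At a vertex, gluing over all scales gives a convolution equation in $\log|x|$ whose kernel is compact, although edges run into the vertex. At the points of $Z$, we deform the coordinate *along* the edge into the complex plane, which makes the dihedral angle complex.

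The classical ingredients are separation of variables in a wedge [9], Kondratiev's Mellin method [15] as used in [4, 1], and Levi's parametrix. The deformation is in the spirit of Hunziker [13]; a different, radial complex scaling is used for planar corners in [5]. Continuation with branch points is familiar for periodic operators [10].

## 2. Conventions

It suffices to treat conjugate exponents $3/2<p<2<q<3$. Set

$$X=W^{1,p}(\mathbb R^3),\qquad Y=X^*=W^{-1,q}(\mathbb R^3).$$

Locally, $H^1\subset X$ and $Y\subset H^{-1}$, and the embeddings $X\subset L^q$ and $L^p\subset Y$ are compact. Hence, for $L=-\operatorname{div}A\nabla$ with $A\in L^\infty$ and for $\chi\in C_c^\infty$, the commutator

$$[L,\chi]u=-A\nabla u\cdot\nabla\chi-\operatorname{div}(uA\nabla\chi)$$

is **compact from $X$ to $Y$**.

Fix $\kappa_0\in\mathbb R\setminus\Sigma$ and write $\kappa=\kappa_0+i\delta$, where $\delta$ may be complex. For a complex symmetric matrix field $G$ close to $I$, put

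$$L(\delta,G)=-\operatorname{div}(a_\kappa G\nabla).$$

For small $|\delta|$, its form becomes coercive after multiplication by a unimodular constant, provided that

$$\operatorname{Re}\delta>C\|\operatorname{Im}G\|_\infty. \tag{2}$$

A change of variables $\Phi$ replaces $G$ by $|\det d\Phi|\,d\Phi^{-1}(G\circ\Phi)\,d\Phi^{-T}$.

A meromorphic operator family is *finitely meromorphic* if its Laurent coefficients of negative order have finite rank. Sums and products preserve this property. We use two standard Banach space theorems.

**Meromorphic Fredholm theorem [11].** If $K(w)$ is finitely meromorphic and compact on a connected open set, and $I-K(w)$ is invertible at one point, then $(I-K(w))^{-1}$ is finitely meromorphic.

**Bochner–Phillips theorem [6].** If $k\in L^1(\mathbb R;\mathcal L(X_0))$ and $I-\hat k(\xi)$ is invertible for every real Fourier frequency $\xi$, then $I-k*$ is invertible on $L^1(\mathbb R;X_0)$.

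## 3. The straight wedge

In this section $D=W_\alpha$, in $\mathbb R^3$ or in the cross-section $\mathbb R^2$. Put

$$h(\alpha,\tau)=\frac{\tanh((\pi-\alpha/2)\tau)}{\tanh(\alpha\tau/2)},\qquad h(\alpha,0)=\frac{2\pi-\alpha}{\alpha},\qquad h(\alpha,\infty)=1.$$

With $\tilde\alpha=2\pi-\alpha$, we have

$$\partial_\tau\log h=\frac{\tilde\alpha}{\sinh\tilde\alpha\tau}-\frac{\alpha}{\sinh\alpha\tau},\qquad \partial_\alpha\log h=-\frac{\tau}{\sinh\tilde\alpha\tau}-\frac{\tau}{\sinh\alpha\tau}. \tag{3}$$

So $\partial_\tau h\neq0$ for $\tau>0$ and $\alpha\ne\pi$, while $\partial_\alpha h<0$ for all $\tau\ge0$.

For $\alpha$ near a fixed $\alpha_0\ne\pi$, let

$$J_\alpha=\operatorname{diag}\Big(\frac{\cos(\alpha/2)}{\cos(\alpha_0/2)},\frac{\sin(\alpha/2)}{\sin(\alpha_0/2)},1\Big),\qquad G_\alpha=(\det J_\alpha)J_\alpha^{-2}.$$

For real $\alpha$, the map $J_\alpha$ takes $W_{\alpha_0}$ onto $W_\alpha$ and is an isometry on each face.

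**Lemma 1.**

*(a) The operator $-\operatorname{div}a_\kappa\nabla+a_\kappa:H^1\to H^{-1}$ is invertible if $\kappa\neq0$ and $\inf_{\tau>0}|\kappa+h(\alpha,\tau)^{\pm1}|>0$ for both signs. For a half-space this means $\kappa\ne0,-1$. In $\mathbb R^2$ the operator is injective whenever $\kappa\neq0,-1$.*

*(b) Let $D=W_{\alpha_0}$, $\alpha_0\neq\pi$, and $\kappa_0=-h(\alpha_0,0)^\varsigma$ with $\varsigma=\pm1$. For complex $\alpha$ close to $\alpha_0$ with $\varsigma\operatorname{Im}\alpha<0$, and all $\delta\ge0$, the operator*

$$-\operatorname{div}(a_\kappa G_\alpha\nabla)+a_\kappa\det J_\alpha:H^1\to H^{-1}$$

*is invertible.*

*Proof.* (a) With $t=-\log r$, the form is

$$\int a_\kappa(\phi)\big(\|\partial_\phi u\|^2+\|\mathcal Bu\|^2\big)\,d\phi,\qquad \mathcal B^2=-\partial_t^2+e^{-2t}(1-\partial_z^2).$$

The norms are those of $L^2(dt\,dz)$, and $z$ is omitted in $\mathbb R^2$. Test functions vanishing near $r=0$ are dense in $H^1$, and $\mathcal B\ge0$ is injective. The spectral theorem for $\mathcal B$ therefore writes $H^1$ as a direct integral over $\tau>0$ of copies of $H^1(S^1)$, with squared norm $\|v'\|^2+\tau^2\|v\|^2$.

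Each fibre is the orthogonal sum of four subspaces. Two consist of the functions supported in one of the two arcs. The other two are spanned by the even and the odd function satisfying $v''=\tau^2v$ in each arc. On these subspaces the form is the scalar product multiplied by

$$\kappa,\qquad 1,\qquad \frac{\kappa+h}{1+h},\qquad \frac{\kappa+h^{-1}}{1+h^{-1}},$$

and there are no cross terms. This proves invertibility.

If $\kappa\ne0,-1$, these multipliers vanish for at most one $\tau$. In $\mathbb R^2$, the operator $\mathcal B$ has no eigenvalues: the solution of $\mathcal B^2v=\tau^2v$ that decays as $r\to\infty$ is the Bessel function $K_{i\tau}(r)\notin L^2(dr/r)$. This proves injectivity.

(b) The Dirichlet problems on the two sides are coercive for $\alpha$ near $\alpha_0$. So it suffices to invert the Schur complement on the space of traces on the interface. This complement is holomorphic in $\alpha$. For real $\alpha$, since $J_\alpha$ is isometric on the faces, its form on even traces is the spectral multiplier

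$$2\tau\big[\kappa\tanh(\alpha\tau/2)+\tanh((\pi-\alpha/2)\tau)\big].$$

On odd traces, $\tanh$ is replaced by $\coth$. These multipliers define bounded forms on the trace space that are holomorphic in $\alpha$, so the formulas persist for complex $\alpha$. It remains to check that $\kappa+h(\alpha,\tau)^{\pm1}\neq0$ for $\tau\in[0,\infty]$.

At $\alpha=\alpha_0$, the real part vanishes only for exponent $\varsigma$ and $\tau=0$. By uniform continuity, we need only consider exponent $\varsigma$ and $\tau\le1$. There,

$$\operatorname{Im}h^\varsigma=\operatorname{Im}\alpha\;\partial_\alpha(h^\varsigma)(\operatorname{Re}\alpha,\tau)+O(|\operatorname{Im}\alpha|^2)>0$$

by (3). Since $\operatorname{Im}\kappa\ge0$, the claim follows. ∎

For the rest of this section assume

$$\kappa_0\notin\{0,-1,-h(\alpha,0),-h(\alpha,0)^{-1}\}. \tag{4}$$

Put $\varrho=\min(r,1)$. Let $V_s$ be the completion of $C_c^\infty(\mathbb R^2\setminus0)$ for the norm $\|\varrho^s\nabla v\|_2+\|\varrho^{s-1}v\|_2$. For $s>0$, we have $V_{-s}\subset H^1\subset V_s$. For $\sigma=(\delta,\Gamma)$, with $\Gamma$ a constant complex $3\times3$ matrix, let $L_\sigma$ be the operator of the form

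$$\int_{\mathbb R^2}a_\kappa\,\Gamma(\nabla u,u)\cdot\overline{(\nabla v,v)}.$$

**Lemma 2.** *For each small $s>0$ there is a family of operators $V_s^*\to V_s$, holomorphic near $\sigma_0=(0,I)$, that equals the Lax–Milgram inverse of $L_\sigma$ near $(\delta,I)$ for every small $\delta>0$.*

*Proof.* If Lemma 1(a) gives invertibility at $\kappa_0$, use a Neumann series. Otherwise, exactly one of the even functions $\varkappa(\tau)=-h(\alpha,\tau)^{\pm1}$ takes the value $\kappa_0$, at two points $\pm\eta\neq0$. Choose the sign of $\eta$ so that $\varkappa'(\eta)<0$.

*Step 1: the Mellin symbol.* Consider $\ell(\tau)=-\partial_\phi a_\kappa\partial_\phi+\tau^2a_\kappa$ on $S^1$. By the fibre decomposition above, it is uniformly invertible in the $\tau$-dependent norms for large real $\tau$. The same holds for large $\tau$ in any horizontal strip, since $\tau^2-(\operatorname{Re}\tau)^2=O(|\tau|)$. For $\kappa=\kappa_0$, the only real poles of $\ell^{-1}$ are $0$ and $\pm\eta$.

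By (4), $\int a_{\kappa_0}\,d\phi$ and $\int a_{\kappa_0}^{-1}\,d\phi$ are nonzero. Hence $\ker\ell(0)$ consists of the constants, and the pole at $0$ is double. It corresponds to the solutions $1$ and $\log r$.

Let the real function $\Theta$ span $\ker\ell(\eta)$. Differentiating the eigenvalue equation along $\kappa=\varkappa(\tau)$ and pairing with $\Theta$ gives

$$2\eta\int a_{\kappa_0}\Theta^2=-\varkappa'(\eta)\int_{|\phi|<\alpha/2}(\Theta'^2+\eta^2\Theta^2)>0. \tag{5}$$

So $\pm\eta$ are algebraically simple. By analytic perturbation theory, the principal part of $L_\sigma$ has a homogeneous solution $\mathfrak s_\sigma=r^{i\eta(\sigma)}\Theta_\sigma(\phi)$ that is holomorphic in $\sigma$. Since $\varkappa'(\eta)<0$, we have $\operatorname{Re}(i\eta(\delta,I))>0$ for small $\delta>0$. Thus $\mathfrak s_\sigma$ has locally finite energy for $\sigma$ near such $(\delta,I)$.

Take $s<1/2$ so small that there are no other poles in $|\operatorname{Im}\tau|\le s$, and then take $\delta$ small. The Mellin transform, Plancherel's theorem and a shift of contour [15] give two facts for $v$ supported in $r\le1/2$:

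1. If $v\in V_{-s}$, then $\|v\|_{V_{-s}}\le C\|\operatorname{div}a_\kappa\nabla v\|_{V_s^*}$.
2. If $v\in V_s$ and $\operatorname{div}a_\kappa\nabla v\in V_s^*$, then near $0$ the function $v$ is an element of $V_{-s}$ plus a combination of $1$, $\log r$ and $r^{\pm i\eta(\delta,I)}\Theta_{(\delta,I)}$.

Let $\chi$ be a radial cutoff supported in $r\le1/2$ and equal to $1$ near $0$. Define

$$\mathcal L_\sigma:V_{-s}\times\mathbb C^2\to V_s^*,\qquad (\tilde v,c_0,c_1)\mapsto L_\sigma\big(\tilde v+\chi(c_0+c_1\mathfrak s_\sigma)\big),$$

where $L_\sigma$ acts on $\mathbb R^2\setminus0$. This family is bounded and holomorphic, because the principal part annihilates $1$ and $\mathfrak s_\sigma$, and the lower-order terms map $V_s$ to $V_s^*$. We show that $\mathcal L_{\sigma_0}$ is invertible.

*Step 2: closed range.* Write $1=\chi+\sum\chi_j$, with finitely many $\chi_j$ homogeneous of degree zero at infinity. Choose them so that $a_{\kappa_0}$ agrees on each $\operatorname{supp}\chi_j$ with a constant or half-plane coefficient. Apply fact 1 to $\chi\tilde v$ and Lemma 1(a) to each $\chi_j\tilde v$. The commutators are compact, since $\nabla\chi_j\to0$ at infinity. The term $a_{\kappa_0}\chi\tilde v$ is also compact. We obtain an a priori estimate modulo compact terms, so the range is closed.

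*Step 3: injectivity.* Suppose that $v=\tilde v+\chi(c_0+c_1\mathfrak s_{\sigma_0})$ is a null solution. Test with $(1-\chi(\cdot/\rho))v$, take imaginary parts, and let $\rho\to0$. Integrating $\ell(\eta)\Theta=0$ gives $\int a_{\kappa_0}\Theta=0$, so the result is

$$|c_1|^2\,\eta\int a_{\kappa_0}\Theta^2=0.$$

By (5), $c_1=0$. Then $v\in H^1$, and $v=0$ by Lemma 1(a).

*Step 4: surjectivity.* Take $\sigma=(\delta,I)$ with small $\delta>0$, and data in $V_s^*\subset H^{-1}$. Apply fact 2 to $\chi v$, where $v$ is the Lax–Milgram solution. Finite energy excludes $\log r$ and $r^{-i\eta(\delta,I)}$. So $\mathcal L_\sigma$ is onto.

Injectivity with closed range is stable under small perturbations, and so is the semi-Fredholm index. Hence $\mathcal L_{\sigma_0}$ is invertible. The inverses of $\mathcal L_\sigma$ give the required family. ∎

Let $B_R$ be the ball of radius $R$ about $0$, and let $Y_1\subset Y$ consist of the elements supported in $\overline{B_1}$.

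**Lemma 3.** *For constant symmetric $b$, consider the Lax–Milgram inverse of $L(\delta,I+b)+a_\kappa$ on $\mathbb R^3$, near the points with $b=0$ and small $\delta>0$. It extends to a holomorphic family $R(\delta,b):Y_1\to W^{1,p}(B_2)$ near $(0,0)$.*

*Proof.* Write $f\in Y_1$ as $-\operatorname{div}F'+F_0$, where $F=(F',F_0)\in L^q(B_2)^4$ depends linearly and boundedly on $f$. Take the Fourier transform in $z$, with dual variable $k$. Put $m=\sqrt{1+k^2}$. Then

$$(\nabla'\hat u,ik\hat u,\hat u)=\iota_k(\nabla'\hat u,m\hat u),\qquad \iota_k(v',v_0)=(v',ikv_0/m,v_0/m),$$

and $\iota_k:\mathbb C^3\to\mathbb C^4$ is an isometry. After dilation by $m$, the equation for $\hat u$ is that of Lemma 2 with

$$\Gamma=\iota_k^*\operatorname{diag}(I+b,1)\,\iota_k,\qquad \|\Gamma-I\|\le\|b\|.$$

Since $\varrho\le\varrho(m\,\cdot)$, the continued solution satisfies, uniformly in $k$,

$$\|\varrho^s(\nabla'\hat u,m\hat u)\|_2\le\|\varrho(m\,\cdot)^s(\nabla'\hat u,m\hat u)\|_2\le C\|\varrho(m\,\cdot)^{-s}\hat F\|_2\le C\|\varrho^{-s}\hat F\|_2.$$

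By Plancherel's theorem, $F\mapsto(\nabla u,u)$ continues holomorphically as a map $\varrho^sL^2\to\varrho^{-s}L^2$. For $s<1-2/q$, Hölder's inequality gives $L^q\subset\varrho^sL^2$ and $\varrho^{-s}L^2\subset L^p$ on bounded sets. ∎

This identifies the continuum of singularities anticipated in [1]. At each frequency $k$ along the edge, the limit contains one wave $r^{i\eta}\Theta$, selected by the sign condition (5).

## 4. Local formulas

A **local formula** on an open set $U$ is a pair of bounded operators $Q:Y\to X$ and $K:X\to X$, with $K$ compact. It is **valid for $L$** if both operators take values in $H^1$ and

$$u=QLu+Ku$$

for every $u\in H^1$ with compact support in $U$ and $Lu\in Y$. After inserting cutoffs, local formulas can be transported by charts.

They can also be glued. Let $\chi=\sum\chi_j$ be a finite sum with $\chi_j\in C_c^\infty(U_j)$, and let $(Q_j,K_j)$ be valid on $U_j$. For $u\in H^1_{\rm loc}$ with $Lu$ locally in $Y$,

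$$\chi u=Q^\chi Lu+K^\chi u,\qquad Q^\chi=\sum Q_j\chi_j,\quad K^\chi=\sum\big(Q_j[L,\chi_j]+K_j\chi_j\big). \tag{6}$$

Again $K^\chi$ is compact and both operators take values in $H^1$. They depend only on their arguments near $\operatorname{supp}\chi$. After multiplication by a cutoff, their values are supported in any prescribed neighbourhood of that set.

**Lemma 4.** *Let $x\in\mathbb R^3$ be neither a vertex nor a point of $Z(\kappa_0)$. Near $x$ there is a local formula that is holomorphic in $(\delta,G)$ near $(0,I)\in\mathbb C\times C^1$. On the set (2), it is valid for $L(\delta,G)$, and its operators are holomorphic as maps into $H^1$.*

*Proof.* Pass to a $C^2$ chart and magnify a small ball. Then $a_\kappa$ is constant, or is a half-space or wedge coefficient satisfying (4). Lemma 3 applies, trivially so in the constant case. On $B_{1/2}$ the matrix coefficient is $I+b(x)$, where $b$ is supported in $B_1$, is small in $C^1$, and depends affinely on $G$.

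Let $L_b=L(\delta,I+b)+a_\kappa$ and $L_{ij}=-\partial_ia_\kappa\partial_j$. For constant $b$, expand in powers of its entries:

$$R(\delta,b)=\sum_{\mathbf n}b^{\mathbf n}R_{\mathbf n}(\delta),\qquad \|R_{\mathbf n}\|\le C^{|\mathbf n|+1}.$$

For variable $b$, set $\tilde Rf=\sum b(x)^{\mathbf n}R_{\mathbf n}f$. For $m\in C^1$,

$$\begin{aligned}L_b(mv)={}&m\Big(L_0+\sum b_{ij}L_{ij}\Big)v-\operatorname{div}\big(a_\kappa v(I+b)\nabla m\big)\\&-a_\kappa(I+b)\nabla v\cdot\nabla m-ma_\kappa\sum(\partial_ib_{ij})\partial_jv.\end{aligned}$$

Take $m=b^{\mathbf n}$ and $v=R_{\mathbf n}f$, and sum over $\mathbf n$. The first terms add up to $f$, because $L_bR(\delta,b)f=f$ is an identity of power series in constant $b$. The other terms lie in $Y_1$ by the embeddings of Section 2. Thus, on $B_2$,

$$L_b\tilde R=I+\tilde K,\qquad \|\tilde K\|_{Y_1\to Y_1}\le C\|b\|_{C^1}.$$

So $R[b]=\tilde R(I+\tilde K)^{-1}$ is holomorphic near $(0,0)$.

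Near a point $(\delta,0)$ with $\delta>0$, the series converges in $H^1(\mathbb R^3)$ and the computation holds on $\mathbb R^3$. There $R[b]$ is the Lax–Milgram inverse of $L_b$. By analytic continuation, this remains true on the convex set defined by (2).

Take $Q=\psi R[b]\psi$ and $K=Qa_\kappa$, where $\psi\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. ∎

## 5. Vertices

**Proposition 5.** *Near each vertex there are an integer $N\ge1$, a number $w_0>0$ and a local formula $(Q(w),K(w))$ with the following properties. It is finitely meromorphic for $|w|<w_0$, with no pole except possibly $0$. It is valid for $L(w^N,I)$ when $0<w<w_0$.*

*Proof.* In the chart, $a_\kappa$ is dilation invariant and the operator is $L=L(\delta,G)$. Here $G$ is real, Lipschitz and $C^1$ away from $0$, with $G(0)=I$. Put

$$U_tv=e^{t/2}v(e^t\,\cdot),\qquad G_t=G(e^{-t}\,\cdot),\qquad \beta=\frac3p-\frac32\in\Big(0,\frac12\Big).$$

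Let $\mathcal R=\{1/4\le|x|\le2\}$, and let $X_0\subset X$ consist of the functions supported in $\mathcal R$. For $t\ge0$, scaling and Sobolev's inequality give

$$\begin{gathered}\|U_t\|_{X\to X}\le e^{-\beta t},\qquad \|U_t\|_{H^1\to H^1}\le1,\\ \|U_{-t}v\|_{W^{1,p}(\mathcal R)}\le Ce^{\beta t}\|v\|_X,\qquad \|G_t-I\|_{C^1(\mathcal R)}\le Ce^{-t}.\end{gathered} \tag{7}$$

After a preliminary magnification, the last constant is as small as we wish.

*Step 1: a convolution equation.* Choose a radial $\chi\in C_c^\infty(\{1/2<|x|<1\})$ with $\int\chi(e^tx)\,dt=1$ for $x\neq0$. The angles of the vertex cone belong to $\mathcal A$, so Lemma 4 applies to this cone at every nonzero point. Formula (6) gives operators $Q_{G'}$ and $K_{G'}$, holomorphic in $(\delta,G')$ near $(0,I)$, such that under (2)

$$\chi v=Q_{G'}L(\delta,G')v+K_{G'}v.$$

They take values in $X_0$ and depend only on their arguments in the interior of $\mathcal R$.

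Let $\delta>0$. Let $u\in H^1$ have compact support in $B_{1/4}$, with $f=Lu\in Y$. Set $y(t)=\chi U_{-t}u$. Then $y(t)=0$ for $t\le0$, and $y(t)\to0$ in $H^1$ as $t\to\infty$. Also

$$u=\mathcal Sy:=\int_0^\infty U_ty(t)\,dt.$$

Since $L(\delta,G_t)U_{-t}u=U_t^*f$, we obtain on $\mathbb R$

$$y-k*y=g, \tag{8}$$

where

$$k(t)=K_IU_{-t}|_{X_0},\qquad g(t)=1_{t\ge0}\big[Q_{G_t}U_t^*f+(K_{G_t}-K_I)U_{-t}u\big].$$

The kernel $k$ is holomorphic in $\delta$, takes compact values, and vanishes for $|t|>\log8$. It is norm continuous in $t$, because $K_I$ is compact and $U_t^*$ is strongly continuous.

The definition of $g$ makes sense for all $f\in Y$, $u\in X$ and small complex $\delta$. Write it as $g=\mathcal Qf+\mathcal Ku$. By (7) and $1-\beta>\beta$,

$$\|g(t)\|_{X}\le Ce^{-\beta t}(\|f\|_Y+\|u\|_X). \tag{9}$$

So for $0<\gamma<\beta$, the operators $\mathcal Q$ and $\mathcal K$ are holomorphic with values in $L^1(\mathbb R_+,e^{\gamma t}dt;X_0)$. Moreover, $\mathcal K$ is compact: it is given by a Bochner integrable function with values in the compact operators, which we can approximate by simple functions.

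*Step 2: inversion.* Use the Laplace transform $\hat g(\lambda)=\int e^{-\lambda t}g(t)\,dt$, and put $\mathcal F(\delta,\lambda)=I-\hat k(\lambda)$. This family is entire in $\lambda$. By the Riemann–Lebesgue lemma, it tends to $I$ as $|\operatorname{Im}\lambda|\to\infty$, uniformly for small $\delta$ and $|\operatorname{Re}\lambda|\le1$. Hence $\mathcal F(0,\cdot)^{-1}$ has finitely many poles in that strip.

Choose $\gamma\in(0,\beta)$ so that the poles with $|\operatorname{Re}\lambda|\le\gamma$ are purely imaginary. By the Bochner–Phillips theorem, for small $\delta$ the operator $I-k*$ has holomorphic inverses $\mathcal E_\pm(\delta)$ on $L^1(\mathbb R,e^{\mp\gamma t}dt;X_0)$. They satisfy

$$\mathcal E_+g=\mathcal E_-g+\sum_jP_jg,\qquad (P_jg)(t)=\operatorname*{Res}_{\lambda=\lambda_j}e^{\lambda t}\mathcal F(\delta,\lambda)^{-1}\hat g(\lambda), \tag{10}$$

where $\lambda_j$ runs over the distinct poles with $|\operatorname{Re}\lambda|<\gamma$. For $g\in C_c^\infty$ this is a shift of contour. It extends by density to $g$ in the intersection of the two spaces.

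Near each imaginary pole at $\delta=0$, add a constant finite-rank operator to make $\mathcal F$ invertible. Cramer's rule then gives

$$\mathcal F^{-1}=\mathcal F_1+\mathcal F_2/d.$$

Here $\mathcal F_1$ is holomorphic, $\mathcal F_2$ is a finite sum of rank-one operators with holomorphic factors, and $d$ is a holomorphic scalar function with $d(0,\cdot)\not\equiv0$.

By Weierstrass preparation and Puiseux's theorem, a substitution $\delta=w^N$ makes the $\lambda_j$ holomorphic functions of $w$. For small $w\neq0$ they are distinct, have constant multiplicities, and satisfy $|\operatorname{Re}\lambda_j|<\gamma/2$. The formula for the residue at a multiple pole shows that each $P_j(w)$ is a finite sum of rank-one operators with meromorphic factors. So it is finitely meromorphic as a map

$$L^1(\mathbb R_+,e^{\gamma t}dt;X_0)\to L^1(\mathbb R_+,e^{-\gamma t}dt;X_0),$$

with no pole except possibly $w=0$.

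*Step 3: selection of the outgoing terms.* Each $\operatorname{Re}\lambda_j(w)$ is real analytic for real $w$. After decreasing $w_0$, the set

$$J=\{j:\operatorname{Re}\lambda_j(w)<0\}$$

is therefore independent of $w\in(0,w_0)$. For all complex $|w|<w_0$, define

$$\mathcal E(w)=\mathcal E_-(w^N)+\sum_{j\in J}P_j(w).$$

The function $y$ of Step 1 is bounded and vanishes for $t\leq0$, so $y=\mathcal E_+g$. By (10), $y-\mathcal E_-g$ is an exponential polynomial with exponents $\lambda_j$. Its $L^1$ norm on $[t,t+1]$ tends to zero as $t\to\infty$. So the terms with $j\notin J$ vanish, and $y=\mathcal E(w)g$. Consequently $u=Q(w)f+K(w)u$, where

$$Q(w)=\mathcal S\mathcal E(w)\mathcal Q,\qquad K(w)=\mathcal S\mathcal E(w)\mathcal K.$$

Since $\gamma<\beta$, the map $\mathcal S$ is bounded from $L^1(\mathbb R_+,e^{-\gamma t}dt;X_0)$ to $X$. So both families are finitely meromorphic, and $K(w)$ is compact.

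*Step 4: the values lie in $H^1$.* Fix $w\in(0,w_0)$ and arbitrary $f\in Y$, $u\in X$. By the last assertion of Lemma 4, estimate (9) also holds for the $H^1$ norm of $g(t)$. Likewise, $k(t):X_0\to H^1$ is uniformly bounded.

By the choice of $J$, the function $\tilde y=\mathcal E(w)g$ is integrable on $(-\log8,\infty)$ with values in $X_0$. Each residue in (10) solves the homogeneous convolution equation, so $\tilde y=g+k*\tilde y$. Hence $\tilde y\in L^1(\mathbb R_+;H^1)$, and $\mathcal S\tilde y\in H^1$ by (7). ∎

We may replace $N$ by any multiple, so one $N$ serves for all vertices.

## 6. Edges of varying angle

If $Z(\kappa_0)$ is empty, this section is not needed: take $O=\emptyset$ and $G^\theta=I$ below.

Let $x\in Z(\kappa_0)$, with angle $\alpha_0$ and $\kappa_0=-h(\alpha_0,0)^\varsigma$. Take an analytic chart $\Phi$ at $x$. Precompose it with an analytic map

$$(x',z)\mapsto\big(m(z)x',\ \zeta(z)+c(z)\cdot x'\big),$$

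where the matrix $m(z)$ multiplies the two face directions by positive numbers. Such maps preserve $W_{\alpha_0}$. We choose one so that, along the edge, the derivatives of $\Phi$ in the edge direction and the two face directions are unit vectors, and the last two are orthogonal to the first.

Then $d\Phi(0,z)$ is an orthogonal matrix times $J_{\alpha(z)}$. The pullback $G$ of the coefficient $I$ is therefore analytic, with

$$G(0,z)=G_{\alpha(z)},\qquad \alpha'(0)\neq0.$$

Choose a real $\xi\in C_c^\infty$ with small support, equal near $0$ to the constant $\xi_0=-\varsigma\operatorname{sign}\alpha'(0)$. Put

$$\Psi_\theta(x',z)=(x',z+\theta\xi(x',z)).$$

For small real $\theta$, this is a diffeomorphism preserving the wedge. Since $G$ is analytic, the transformed coefficient

$$\det(d\Psi_\theta)\,d\Psi_\theta^{-1}(G\circ\Psi_\theta)\,d\Psi_\theta^{-T}$$

extends holomorphically to small complex $\theta$, with values in $C^1$.

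Do this at each point of $Z(\kappa_0)$ and return to the original coordinates. We obtain a holomorphic family $G^\theta$ with $G^0=I$. It equals $I$ outside a compact subset of $O$, a finite union of arbitrarily small balls whose closures are disjoint and contain no vertex. For real $\theta$, it is the pullback of $I$ by a diffeomorphism that preserves $D$ and is the identity outside $O$.

We also allow additional deformations of this kind, with either sign, at finitely many other analytic edge points.

**Lemma 6.** *There is a compact neighbourhood $\mathcal Z$ of $Z(\kappa_0)$ such that the following holds for all small $\theta\in i(0,\infty)$. Every point of $\mathcal Z$ has a local formula, holomorphic for $\delta$ near $[0,1]$, that is valid for $L(\delta,G^\theta)$.*

*Proof.* Choose $\mathcal Z$ small and inside the region where $\xi=\xi_0$. Freeze the matrix coefficient, in a chart, at a point of $\mathcal Z$.

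At an edge point the frozen matrix is $G_{\alpha(z+\theta\xi_0)}$, and

$$\varsigma\operatorname{Im}\alpha(z+\theta\xi_0)=-|\theta||\alpha'(z)|+O(|\theta|^2)<0.$$

So Lemma 1(b) applies. At any other point, the frozen matrix is $I+O(|\theta|)$, uniformly, and $a_\kappa$ is a constant or half-space coefficient. Then Lemma 1(a) and a Neumann series apply.

In all cases the frozen operator, with its zeroth-order term $m_0$ added, is invertible from $H^1$ to $H^{-1}$ for $\delta\in[0,1]$. It remains invertible, for $\delta$ near $[0,1]$, if we restore the true coefficient on a sufficiently small neighbourhood of the point. If $R$ is the inverse and $\psi$ is a cutoff, take $Q=\psi R\psi$ and $K=Qm_0$. ∎

## 7. The quasi-static resolvent

Let $P=\nabla\Delta^{-1}\operatorname{div}$ be the projection onto gradient fields. It is bounded on $L^r(\mathbb R^3)^3$ for $1<r<\infty$. Fix a ball $B\supset\overline D\cup\overline O$, and extend functions on $B$ by zero. With $A=a_\kappa G^\theta$, define

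$$M=I+P(A-I)\quad\text{on }L^r(B)^3.$$

In $L^2$, the equation $ME=F$ is equivalent to

$$E=F+\nabla u|_B,\qquad u\in\dot H^1(\mathbb R^3),\qquad -\operatorname{div}A\nabla u=\operatorname{div}\big((A-I)F\big). \tag{11}$$

So $M$ has an inverse $S(\kappa,\theta)$ on $L^2$ whenever the Lax–Milgram lemma applies.

**Proposition 7.** *Let $N$ be as in Section 5. For every small $w_1>0$, and then every sufficiently small $\theta\in i(0,\infty)$, the family*

$$S(\kappa_0+iw^N,\theta):L^q(B)^3\to L^p(B)^3$$

*continues from a neighbourhood of $w_1$ to a finitely meromorphic family near $[0,w_1]$.*

*Proof.* Let $\chi\in C_c^\infty$ equal $1$ on $B$. Cover $\operatorname{supp}\chi\setminus\operatorname{int}\mathcal Z$ by finitely many neighbourhoods from Lemma 4 and Proposition 5, the latter disjoint from $O$. Their formulas are defined on a common disc $|w|<w_0\le1$ for all small $\theta$.

Choose $w_1<w_0$. Then choose $\theta$ so small that (2) holds near $\delta=w_1^N$. Finally, cover $\mathcal Z$ using Lemma 6. Formula (6) gives operators $Q^\chi(w)$ and $K^\chi(w)$ that are finitely meromorphic near $[0,w_1]$ and valid for real $w$ near $w_1$.

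In (11), $u=\mathcal NE$, where $\mathcal NE=(-\Delta)^{-1}\operatorname{div}((A-I)E)$. The map $\mathcal N:L^p(B)^3\to W^{1,p}_{\rm loc}$ is bounded and holomorphic in $w$. Thus for $F\in L^q$ and real $w$ near $w_1$, the field $E=SF$ satisfies

$$(I-K_1(w))E=Q_1(w)F,\qquad M(w)E=F, \tag{12}$$

where

$$K_1=\nabla K^\chi\mathcal N,\qquad Q_1F=F+\nabla Q^\chi\operatorname{div}\big((A-I)F\big).$$

The operator $K_1$ is compact on $L^p(B)^3$, and $K_1(w_1)$ takes values in $L^2$. So the finite-dimensional space $\ker(I-K_1(w_1))$ lies in $L^2$, where $M(w_1)$ is injective.

Choose a complement of the range of $I-K_1(w_1)$. It has the same dimension as the kernel. Choose a finite-rank operator $\Pi$ on $L^p(B)^3$, with values in this complement, such that $\Pi M(w_1)$ is injective on the kernel. Then $I-K_1+\Pi M$ is invertible at $w_1$. By (12),

$$S=(I-K_1+\Pi M)^{-1}(Q_1+\Pi).$$

The meromorphic Fredholm theorem completes the proof. ∎

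**Removing the deformation.** For real $\theta$, a change of variables in (11) shows that

$$1_{B\setminus O}\,S(\kappa,\theta)\,1_{B\setminus O}$$

does not depend on $\theta$. For $\kappa$ near $\kappa_0+iw_1^N$, the same then holds for small complex $\theta$, by holomorphy. Now continue along $(0,w_1]$. Since $S(\kappa,0)$ is holomorphic for $\operatorname{Im}\kappa>0$, we obtain the following.

**Corollary 8.** *For small $w$ with $|\arg w|<\pi/(2N)$, the family $1_{B\setminus O}S(\kappa_0+iw^N,0)1_{B\setminus O}:L^q\to L^p$ agrees with a family that is finitely meromorphic in a full disc about $w=0$.*

The sector parametrizes an upper half-disc about $\kappa_0$. In particular, the operator continues holomorphically across all real $\kappa\ne\kappa_0$ close to $\kappa_0$.

### Proof of Theorem 2

Let $T=1_DP1_D$ on $L^2(D)^3$, so $0\le T\le1$. The gradient of the single-layer potential maps $H^{-1/2}(\partial D)$ isometrically onto a reducing subspace of $P1_DP$. By Green's formula and the jump relations, it carries $\frac12-\mathsf K^*$ to $P1_DP$; see [14, 12]. The operators $P1_DP$ and $T$ are unitarily equivalent off their kernels. So it suffices to study $T$ on $(0,1)$. For $t=1/(1-\kappa)$,

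$$(T-t)^{-1}=(\kappa-1)\,1_DS(\kappa,0)1_D.$$

The points $t_0\in(0,1)$ with $\frac12-t_0\notin\Lambda$ correspond exactly to negative $\kappa_0\notin\Sigma$. Fix such a point, a ball $D_0\Subset D$, and a set $O$ disjoint from $D_0$.

Fields in the range of $T$ are curl-free in $D$, and fields in the range of $I-T$ are divergence-free in $D$. The range of $1_{(0,1)}(T)$ is the closure of the range of $T(I-T)$, so it consists of harmonic fields. Therefore *restriction to $D_0$ is injective on it*.

For $F\in L^q(D_0)^3$, Corollary 8 continues $\langle(T-t)^{-1}F,F\rangle$ across a punctured real neighbourhood of $t_0$ that does not depend on $F$. By Stone's formula, the spectral measure of $F$ has an analytic density there.

Let $e$ be a Borel null set in this punctured neighbourhood. Then $1_e(T)F=0$ for all such $F$. So every field in the range of $1_e(T)$ vanishes on $D_0$, and $1_e(T)=0$. Thus $T$ is purely absolutely continuous in the punctured neighbourhood.

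It follows that the singular spectrum of $\mathsf K^*$ is carried by a set accumulating only at $\Lambda$. This set is countable, so there is no singular continuous spectrum.

Next, $1_{\{t_0\}}(T)$ is the nontangential strong limit of $(t_0-t)(T-t)^{-1}$. Its compression to $D_0$ is therefore a linear combination of Laurent coefficients of negative order from Corollary 8, and has finite rank. Since restriction to $D_0$ is injective, the eigenspace is finite dimensional.

Finally, up to an affine change of variable and normalization, the polarizability measure is the spectral measure of $T$ for a constant field. For constant angles we have $O=\emptyset$, so the argument with Stone's formula applies to every $F\in L^q(D)^3$. ∎

## 8. Proof of Theorem 1

Take $B$ large enough to contain $\operatorname{supp}F$ as well, and take $\overline O$ disjoint from $\operatorname{supp}F$.

**Lemma 9.** *Let $v=(E,H)\in L^p_{\rm loc}$ solve (1) in $\mathbb R^3\setminus\overline O$, with $F=0$ and nonzero complex $\varepsilon,\mu$. Suppose that $v$ is radiating and $\operatorname{Re}\int_{\partial B}(E\times\overline H)\cdot n\le0$. Then $v=0$.*

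*Proof.* Rellich's lemma [7, Chapter 6] states that these two conditions force $v=0$ outside $B$. Away from $\partial D$, the field is analytic. If it vanishes on one side near a face point, it solves a constant-coefficient Maxwell system in a full neighbourhood of that point. It is then analytic there, and so vanishes on both sides. Finally, removing the edges and vertices does not disconnect $\mathbb R^3\setminus\overline O$. ∎

*Step 1: the integral equation.* A point can belong to both $Z(\varepsilon)$ and $Z(\mu)$ only if $\varepsilon=\mu$ or $\varepsilon\mu=1$. The second case is excluded, and in the first the signs chosen in Section 6 agree. So one deformation $G^\theta$ serves for both coefficients. Put

$$\mathcal V=\operatorname{diag}\big(a_{\varepsilon+i\delta}G^\theta-I,\ a_{\mu+i\nu\delta}G^\theta-I\big).$$

With $g_\omega=e^{i\omega|x|}/(4\pi|x|)$, the outgoing solution operator in vacuum is

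$$\mathcal G=\begin{pmatrix}\omega^2+\nabla\operatorname{div}&i\omega\operatorname{curl}\\-i\omega\operatorname{curl}&\omega^2+\nabla\operatorname{div}\end{pmatrix}g_\omega*.$$

The radiating Maxwell problem with coefficients $I+\mathcal V$ is equivalent to

$$u=\mathcal G(F+\mathcal Vu). \tag{13}$$

On $B$ we have $\mathcal G=-\operatorname{diag}(P,P)+\mathcal C$, where $\mathcal C$ has kernel $O(|x-y|^{-2})$. So $\mathcal C$ is compact on $L^2(B)$. It is also compact from $L^p(B)$ to $L^q(B)$, because $1/p-1/q<1/3$. With

$$\mathbf S=\operatorname{diag}\big(S(\varepsilon+i\delta,\theta),\,S(\mu+i\nu\delta,\theta)\big),$$

equation (13) on $B$ becomes

$$u=\mathbf Sg,\qquad (I-\mathcal C\mathcal V\mathbf S)g=\mathcal GF\quad\text{in }L^q(B)^6. \tag{14}$$

For $\theta=0$ and $\delta>0$, integration by parts gives

$$\operatorname{Re}\int_{\partial B}(E_\delta\times\overline{H_\delta})\cdot n+\omega\delta\int_D\big(|E_\delta|^2+\nu|H_\delta|^2\big)\le\omega\Big|\int F\cdot\overline{u_\delta}\Big|. \tag{15}$$

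Lemma 9 with $O=\emptyset$ then gives uniqueness. By the Fredholm alternative, (13) is uniquely solvable in $L^2(B)$, and $u_\delta$ is real analytic in $\delta>0$.

*Step 2: continuation.* Apply Proposition 7 to $\varepsilon$ and $\mu$ with a common $N$, using the variable $\nu^{1/N}w$ for $\mu$. If $\nu=0$, then $S(\mu,\theta)$ is simply a fixed bounded operator on $L^2$.

Choose $w_1$ small. Then choose $\theta\in i(0,\infty)$ so small that (13) remains uniquely solvable near $w=w_1$ for all deformation parameters of modulus at most $2|\theta|$. The meromorphic Fredholm theorem applies to (14). So its solution continues meromorphically, with values in $L^p(B)^6$, to a neighbourhood of $[0,w_1]$. Formula (13) extends it to $\mathbb R^3$.

For real $\theta$, pulling back $E$ and $H$ as one-forms turns the undeformed solution into the deformed one. This changes neither the source nor the fields outside $O$. By holomorphy in $\theta$, the two solutions also agree outside $O$ for our imaginary $\theta$, when $w$ is near $w_1$. Continuing along $(0,w_1]$, we obtain a convergent expansion

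$$u_{w^N}=\sum_{k\ge-m}w^ku^{(k)}\qquad\text{in }L^p_{\rm loc}(\mathbb R^3\setminus\overline O)$$

for small $w>0$. By (13), every coefficient is radiating, and the convergence is uniform near $\partial B$.

*Step 3: there is no pole.* Suppose that $m>0$ and that $v=u^{(-m)}$ is nonzero in $\mathbb R^3\setminus\overline O$. Then $v$ solves the homogeneous lossless system there.

The right side of (15) is $O(w^{-m})$. Drop the nonnegative volume term, multiply by $w^{2m}$, and let $w\downarrow0$. This shows that the flux of $v$ through $\partial B$ is nonpositive. Lemma 9 gives $v=0$, a contradiction.

So only nonnegative powers occur, and $u_0=u^{(0)}$ is a radiating solution of (1) outside $\overline O$. The neighbourhood $O$ of $Z$ is arbitrarily small, and $N$ does not depend on it. This proves the theorem. ∎

## 9. Proof of Theorem 3

Here $O=\emptyset$. Take $B\supset\overline\Omega$. Let $\Sigma'$ consist of $\Sigma$ and the real points across which $S(\kappa,0):L^q(B)^3\to L^p(B)^3$ does not continue holomorphically from the upper half-plane. By Corollary 8, this closed set accumulates only at $\Sigma$. For $\varepsilon,\mu\notin\Sigma'$, the family $\mathbf S$ is holomorphic at $\delta=0$.

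Define

$$\mathcal M(E,H)=\omega^{-1}(i\operatorname{curl}H,-i\operatorname{curl}E)-(E,H)$$

on $L^2(\Omega)^6$, with the boundary condition $E\times n=0$. This operator is self-adjoint, and it is Fredholm by the Maxwell compactness theorem [20]. The cavity problem is $\mathcal Mu=F+\mathcal Vu$.

Choose an open set $B'\Subset\Omega$ containing $\overline D\cup\operatorname{supp}F$, and a nonzero $\psi_0\ge0$ in $C_c^\infty(B')$. For a basis $(e_j)$ of $\ker\mathcal M$, set $\Pi=\sum\langle\cdot,\psi_0e_j\rangle\psi_0e_j$. A null vector of $\mathcal M-i\Pi$ lies in $\ker\mathcal M$ and vanishes where $\psi_0>0$, so it is zero by analyticity. Hence $\mathcal G_\Omega=(\mathcal M-i\Pi)^{-1}$ exists.

Let $\psi\in C_c^\infty(\Omega)$ equal $1$ near $\overline{B'}$. On functions supported in $B'$,

$$\mathcal G_\Omega=\psi\mathcal G-\mathcal G_\Omega\big([\mathcal M,\psi]-i\Pi\big)\mathcal G.$$

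The last term maps $L^p(B')$ to fields in $L^2(\Omega)$ that are smooth in the interior. So the equation

$$u=\mathcal G_\Omega(F+\mathcal Vu-i\Pi u)$$

takes the form (14) on $B'$, with $\mathcal C\mathcal V$ replaced by another holomorphic compact family $L^p\to L^q$. For $\delta>0$ it is uniquely solvable, by the energy identity and the unique continuation argument of Lemma 9. Therefore $u_\delta\in L^p(\Omega)$ is meromorphic at $\delta=0$.

Suppose it has a pole of order $m\ge1$, with leading coefficient $v\neq0$. The energy estimate (15), now without boundary term, gives

$$\int_D\big(|\delta^mE_\delta|^2+\nu|\delta^mH_\delta|^2\big)\le C\delta^{m-1}\le C.$$

If $\nu=0$, then $\delta^mH_\delta$ is also bounded in $L^2(D)$, by (14) and the $L^2$ boundedness of $S(\mu,0)$. So $v\in L^2(D)$ in either case.

Then $v=\mathcal G_\Omega(\mathcal V|_{\delta=0}\,v-i\Pi v)$ is a nonzero $L^2$ solution of the homogeneous cavity problem, contrary to the hypothesis. ∎
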